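\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{qu}[thm]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\QH}{QH}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bla}{{\boldsymbol{\lambda}}}
\newcommand{\bmu}{{\boldsymbol{\mu}}}

\title[On the generation conjecture]{On the generation conjecture for Hilbert schemes of points on toric surfaces}
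\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quantum multiplication by divisors on the Hilbert schemes of points of a non-compact semiprojective toric surface, through a degeneration whose eigenvalues are governed by contents and symbols of partitions. We show that the joint spectrum is simple, so that divisors generate the localized equivariant quantum cohomology. For the minimal resolutions of the Kleinian singularities of type $A$, this proves the generation conjecture of Maulik and Oblomkov.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In the quantum cohomology of a smooth variety, the products that are easiest to compute are the products by divisors, since they involve only two-point Gromov--Witten invariants. For many symplectic resolutions, they form a family of commuting operators of Gaudin type, given by explicit Lie-theoretic formulas \cite{BMO,MOk}. These formulas determine the whole ring as soon as the joint spectrum of the family is simple. Maulik and Okounkov ask in \cite[Chapter 1]{MOk} whether this is the case for every Nakajima quiver variety.

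For Hilbert schemes of points, the question cannot be settled in classical cohomology. Already for six points in the plane, two fixed points of the torus give the same value to every divisor class. Okounkov and Pandharipande \cite{OP} computed quantum multiplication by the divisor on the Hilbert schemes of the plane, and observed that its eigenvalues are distinct. This was extended to framed sheaves of any rank on the plane in \cite{MOk}.

The next surfaces to consider are the minimal resolutions $\mathcal{A}_{l-1}$ of the singularities $\C^2/\mu_l$. Maulik and Oblomkov \cite{MOb} expressed quantum multiplication by divisors on their Hilbert schemes in terms of the basic representation of $\widehat{\mathfrak{gl}}_l$, and they formulated the following statement.

\begin{conj}[Generation conjecture, \cite{MOb}]
\label{conj:generation}
For all $l\geq 2$ and $n\geq 1$, the joint eigenspaces of the operators of quantum multiplication by divisors on the localized equivariant quantum cohomology of the Hilbert scheme of $n$ points of $\mathcal{A}_{l-1}$ are one-dimensional.
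\end{conj}

Their determination of the full quantum cohomology ring is conditional on this conjecture. So are results on the Gromov--Witten and Donaldson--Thomas theories of $\mathcal{A}_{l-1}\times\PP^1$ \cite{Maulik,MOb-DT} and on the symmetric products of $\mathcal{A}_{l-1}$ \cite{CG}. Some comparisons between these theories have since been reached by other routes, see for instance \cite{MOOP}. To our knowledge, the conjecture itself has remained open.

A difficulty of the same kind occurs in Calogero--Moser theory, where one needs the spectrum of the Gaudin algebra of the complex reflection group $G(l,1,n)$. Jacon and Lacabanne \cite{JL}, building on \cite{Lacabanne}, replace the Gaudin algebra by its Jucys--Murphy degeneration. The decomposition given by the degenerate algebra is coarser than the original one, but it can be computed on a Fock space with a basis indexed by $l$-partitions, by means of contents and symbols. When it is fine enough, it settles the original question.

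In this paper, we also use a degeneration, here of quantum multiplication. The analogue of the Jucys--Murphy limit, which is classical cohomology, is too coarse. We therefore stop the degeneration one step earlier, and keep the curves contracted by the Hilbert--Chow morphism, which we call punctual. The argument works for a larger class of surfaces, and our main result is the following, see Theorem~\ref{thm:main} for a more precise form.

\begin{thm}
\label{thm:intro-main}
Let $S$ be a smooth toric surface whose fan has a two-dimensional convex support, different from the whole plane. For every $n\geq1$, quantum multiplication by divisors on the Hilbert scheme of $n$ points of $S$ has simple joint spectrum. This remains true if one only counts punctual curves. In particular, Conjecture~\ref{conj:generation} holds.
\end{thm}

Besides the surfaces $\mathcal{A}_{l-1}$, the theorem covers the minimal resolutions of all cyclic quotient singularities, the surface $\PP^1\times\C$, and their toric blow-ups.

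In the punctual limit, an eigenvalue is a sum of $l$ eigenvalues for the plane, one for each two-dimensional cone of the fan. The problem is to recover the terms from their sum. We do this by looking at poles in the equivariant parameters: the poles of each term lie inside the corresponding cone, so different terms cannot cancel. What is left to prove is our second result, which concerns the plane alone, see Theorem~\ref{thm:pole}.

\begin{thm}
\label{thm:intro-pole}
Consider two of the eigenvalues of quantum multiplication by the divisor on the Hilbert scheme of $n$ points of $\C^2$, attached to distinct partitions, as power series in the quantum parameter. In their difference, some coefficient of degree at most $n$ has a pole at a positive rational value of the ratio $t_2/t_1$ of the equivariant parameters.
\end{thm}

Its proof compares the eigenvalues at $t_1=0$, at $t_2=0$ and at $t_1+t_2=0$. Limits of this kind are not new. A limit equivalent to the first two gives the simplicity of the spectrum in \cite{OP}, and the expansion around $t_1+t_2=0$ plays a central role in \cite{OP} and \cite{MOb}. The new ingredients are the location of the poles and a combinatorial statement on symbols, which shows that the three limits are incompatible with the absence of poles.

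\medskip

The paper is arranged as follows. Section~\ref{sec:quantum} defines the eigenvalues and describes their punctual limit. Section~\ref{sec:fock} deals with the plane: we locate the poles using contents and compute the three specializations in the Fock space. Section~\ref{sec:symbols} contains the combinatorics of symbols and the proof of Theorem~\ref{thm:intro-pole}. We prove Theorem~\ref{thm:intro-main} and draw its consequences in Section~\ref{sec:generation}. Section~\ref{sec:questions} records some cases that we do not settle.

\section{Quantum multiplication by divisors}
\label{sec:quantum}

The eigenvalues that we study are power series, labelled by the fixed points of the torus. We first define them, and then explain how they decompose in the punctual limit.

\subsection{Set-up}
\label{sec:set-up}

Let $T=(\C^*)^2$, with Lie algebra $\mathfrak{t}$. We write $R=\C[\mathfrak{t}]$ for the equivariant cohomology of a point and $K$ for its field of fractions. Let $S$ be a smooth toric surface with torus $T$.

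\medskip
\begin{center}
\fbox{\parbox{0.8\textwidth}{\textbf{Hypothesis.} The support of the fan of $S$ is convex, of dimension two, and is not the whole plane.}}
\end{center}
\medskip

Thus $S$ is projective over an affine variety, and its fan lies in a closed half-plane. We list the primitive generators $\rho_0,\ldots,\rho_l$ of the rays in their natural order. For $1\leq i\leq l$, let $\sigma_i$ be the cone spanned by $\rho_{i-1}$ and $\rho_i$, let $U_i\simeq\C^2$ be the corresponding chart, and let $o_i$ be its origin. The tangent weights $(t_1^{(i)},t_2^{(i)})$ at $o_i$ form the basis of $\mathfrak{t}^*$ dual to $(\rho_{i-1},\rho_i)$.

\begin{ex}
\label{ex:A}
For $\mathcal{A}_{l-1}$, one can take $\rho_i=(i,1)$. In the coordinates $(\xi_1,\xi_2)$ on $\mathfrak{t}$, we have $t_1^{(i)}=i\xi_2-\xi_1$ and $t_2^{(i)}=\xi_1-(i-1)\xi_2$.
\end{ex}

We identify a partition $\lambda$ with its set of boxes $(a,b)$, where $a\geq1$ and $1\leq b\leq\lambda_a$. Its size is $|\lambda|$ and its conjugate is $\lambda'$. It defines the monomial ideal $I_\lambda\subset\C[x,y]$ whose quotient has basis $(x^{b-1}y^{a-1})_{(a,b)\in\lambda}$.

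Let $X=S^{[n]}$ be the Hilbert scheme of $n$ points of $S$. Its $T$-fixed points are indexed by the $l$-partitions $\bla=(\lambda^{(1)},\ldots,\lambda^{(l)})$ of $n$, where $\lambda^{(i)}$ describes the part of the subscheme supported at $o_i$. We denote by $\phi_\bla\colon H_T^*(X)\to R$ the restriction to such a point.

An equivariant line bundle $L$ on $S$ gives a tautological bundle $L^{[n]}$ on $X$, whose fibre at a subscheme $Z$ is $H^0(Z,L|_Z)$. The divisor classes that we use are
\[
 D=c_1(\mathcal{O}^{[n]})\qquad\text{and}\qquad D_L=c_1(L^{[n]})-D.
\]
They satisfy
\begin{equation}
\label{eq:DL}
 \phi_\bla(D_L)=\sum_{i=1}^l|\lambda^{(i)}|\,c_1(L)|_{o_i}.
\end{equation}

\subsection{Definition of the eigenvalues}
\label{sec:eigenvalues}

Let $\Lambda$ be the ring of formal series $\sum_\beta a_\beta Q^\beta$, where $a_\beta\in K$ and $\beta$ runs over the effective curve classes of $X$, taken modulo torsion. It is a local domain with residue field $K$, and it is complete for the filtration by the degree with respect to an ample class. The small quantum product is
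\begin{equation}
\label{eq:product}
 \gamma*\gamma'=\sum_\beta Q^\beta\,(\ev_3)_*\left(\ev_1^*\gamma\cdot\ev_2^*\gamma'\cap[\overline{M}_{0,3}(X,\beta)]^{\mathrm{vir}}\right).
\end{equation}
The evaluation maps are proper, because $X$ is projective over an affine variety. Hence, for $\gamma,\gamma'\in H_T^*(X)$, each coefficient in \eqref{eq:product} belongs to $H_T^*(X)$, without localization. We denote by $\QH(X)$ the commutative associative algebra $(H_T^*(X)\otimes_R\Lambda,*)$.

By the localization theorem, the maps $\phi_\bla$ identify $H_T^*(X)\otimes_RK$ with a product of copies of $K$. Let $\epsilon_\bla$ be the primitive idempotents of this product. Since $\Lambda$ is complete, they lift uniquely to orthogonal idempotents $e_\bla$ of $\QH(X)$, and these form a $\Lambda$-basis.

\begin{defn}
The \emph{eigenvalue} of $\gamma\in H_T^*(X)$ at the $l$-partition $\bla$ is the series $E_\bla(\gamma)\in\Lambda$ such that $\gamma*e_\bla=E_\bla(\gamma)\,e_\bla$.
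\end{defn}

The constant term of $E_\bla(\gamma)$ is $\phi_\bla(\gamma)$. The joint spectrum of the divisors is simple if any two distinct $l$-partitions give different eigenvalues to some divisor.

\subsection{The punctual limit}
\label{sec:punctual}

Let $\pi\colon X\to\Sym^nS$ be the Hilbert--Chow morphism, and let $L$ be an ample line bundle on $S$. The class $D_L$ is the pull-back of an ample class on $\Sym^nS$, and $D$ is ample relative to $\pi$. We say that an effective class $\beta$ is \emph{punctual} if $D_L\cdot\beta=0$. A connected curve has a punctual class if and only if it is contracted by $\pi$. We obtain a continuous morphism of $K$-algebras
\[
 \spe\colon\Lambda\to K[[z]],\qquad
 Q^\beta\mapsto\begin{cases}(-z)^{D\cdot\beta}&\text{if $\beta$ is punctual,}\\0&\text{otherwise.}\end{cases}
\]
Applying $\spe$ to \eqref{eq:product} gives the \emph{punctual product}. By uniqueness of the lifting of idempotents, the eigenvalues for this product are the series $\spe E_\bla(\gamma)$.

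Consequently, the partition of the set of fixed points defined by the punctual eigenvalues is coarser than the one defined by the full eigenvalues. This is the counterpart of the comparison between the Jucys--Murphy and Gaudin algebras in \cite[Theorem 1.10]{Lacabanne} and \cite[Section 2]{JL}. It is thus enough to separate the $l$-partitions in the punctual limit.

When $S=\C^2$, with tangent weights $t_1,t_2$, all curves are punctual. For a partition $\lambda$, we then write
\[
 E_\lambda(t_1,t_2;z)=\spe E_\lambda(D)\in\C(t_1,t_2)[[z]],
\]
and we set $E_\emptyset=0$. The following factorization is known. For $\mathcal{A}_{l-1}$, it is contained in the computation of the punctual invariants in \cite{MOb}, and for toric surfaces it follows from \cite{Cheong}. We recall the argument.

\begin{prop}
\label{prop:factorization}
For every $l$-partition $\bla$ of $n$, we have
\[
 \spe E_\bla(D)=\sum_{i=1}^lE_{\lambda^{(i)}}(t_1^{(i)},t_2^{(i)};z).
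\]
\end{prop}

\begin{proof}
A $T$-fixed stable map of punctual class lies over a fixed point $\sum_in_io_i$ of $\Sym^nS$. For $\mathbf{n}=(n_1,\ldots,n_l)$, set $Y_{\mathbf{n}}=\prod_iU_i^{[n_i]}$. On the open subset of $Y_{\mathbf{n}}$ where the $l$ subschemes are pairwise disjoint in $S$, taking their union defines an equivariant \'etale map to $X$. This map identifies the formal neighbourhood of the fibre of $Y_{\mathbf{n}}$ over $(n_1o_1,\ldots,n_lo_l)$ with the formal neighbourhood of $\pi^{-1}(\sum_in_io_i)$. All the $T$-fixed stable maps to $Y_{\mathbf{n}}$ lie in that fibre.

Identify $H_T^*(X)\otimes K$ with $\prod_{\mathbf{n}}H_T^*(Y_{\mathbf{n}})\otimes K$ by restriction to the fixed points. By virtual localization \cite{GP}, the pairing and the punctual three-point invariants of $X$ are the sums over $\mathbf{n}$ of those of $Y_{\mathbf{n}}$. The punctual ring of $X$ is therefore the product of the quantum cohomology rings of the $Y_{\mathbf{n}}$, with all quantum parameters equal to $-z$.

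By the equivariant form of the product formula \cite{Behrend}, the ring of $Y_{\mathbf{n}}$ is the tensor product of the rings of the $U_i^{[n_i]}$. The idempotent attached to $\bla$ is the tensor product of the idempotents attached to the $\lambda^{(i)}$, since both lift $\epsilon_\bla$. Finally, $D$ corresponds to the sum of the classes $D$ of the factors. The formula follows.
\end{proof}

\section{The Fock space and the case of the plane}
\label{sec:fock}

In this section, $S=\C^2$ and $R=\C[t_1,t_2]$. We write $H=H_T^*((\C^2)^{[n]})$, and we regard the quantum product as a product on $H[[z]]$. We keep the notation $\phi_\lambda$, $\epsilon_\lambda$ and $e_\lambda$. We also set
\[
 g_k=\frac{z^k}{1-z^k}\qquad(k\geq1).
\]

\subsection{The operator of Okounkov and Pandharipande}
\label{sec:OP}

The Fock space $\mathcal{F}=\C[p_1,p_2,\ldots]$ is the ring of symmetric functions, and $\mathcal{F}^n$ is its component of degree $n$. For $k>0$, let $\alpha_{-k}$ be multiplication by $p_k$ and let $\alpha_k=k\,\partial/\partial p_k$. We consider the operators
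\begin{align*}
 \mathsf{M}_0&=-\frac{t_1+t_2}{2}\sum_{k>0}(k-1)\,\alpha_{-k}\alpha_k+\frac12\sum_{j,k>0}\left(t_1t_2\,\alpha_{-j}\alpha_{-k}\alpha_{j+k}-\alpha_{-j-k}\alpha_j\alpha_k\right),\\
 \mathsf{R}&=\sum_{k>0}k\,g_k\,\alpha_{-k}\alpha_k.
\end{align*}
We denote by $P_\lambda^{(\alpha)}$ the monic Jack symmetric function. It is regular at $\alpha=1$, where it is the Schur function $s_\lambda$, and at $\alpha=\infty$, where it is the monomial symmetric function $m_\lambda$ \cite[VI.10]{Macdonald}.

The next theorem collects the results that we need from \cite{OP}. Part (1) is Theorem 1 of that paper, in the variable $z=-q$. Part (2) is recalled there and goes back to \cite{Nakajima,Vasserot,LQW}.

\begin{thm}[\cite{OP}]
\label{thm:OP}
The Nakajima basis gives an isomorphism of $R$-modules $H\simeq\mathcal{F}^n\otimes R$ with the following properties.
\begin{enumerate}
\item Cup product by $D$ is the operator $\mathsf{M}_0$, and quantum multiplication by $D$ is
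\[
 \mathsf{M}=\mathsf{M}_0-(t_1+t_2)(\mathsf{R}-ng_1).
\]
\item For $t_1=1$ and $t_2=u$, the class of the fixed point $I_\lambda$ is proportional to $P_\lambda^{(-1/u)}$ over $\C(u)$.
\item For $t_1+t_2=0$ and $t_1\neq 0$, the quantum product is the cup product.
\end{enumerate}
\end{thm}

For $\tau=(\tau_1,\tau_2)\in\C^2$, the \emph{$\tau$-content} of a box $(a,b)$ is the number $(b-1)\tau_1+(a-1)\tau_2$. The weights of $\mathcal{O}^{[n]}$ at $I_\lambda$ are the opposites of the $(t_1,t_2)$-contents of the boxes of $\lambda$. In particular,
\[
 \phi_\lambda(D)=-c_\lambda,\qquad\text{where}\quad c_\lambda=\sum_{(a,b)\in\lambda}\bigl((b-1)t_1+(a-1)t_2\bigr).
\]

\begin{rem}
At $\tau=(1,-1)$, we recover the usual contents. If $\mathcal{F}^n$ is identified with the centre of the group algebra of the symmetric group, then $-\mathsf{M}_0$ becomes multiplication by the sum of the Jucys--Murphy elements. The sum of the contents does not determine the partition: for example, $c_{(4,1,1)}=c_{(3,3)}=6t_1+3t_2$.
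\end{rem}

\subsection{Contents and poles}
\label{sec:poles}

We say that $\tau\in\C^2\setminus\{0\}$ is \emph{resonant} if $\tau_1\neq0$ and $\tau_2/\tau_1\in\Q_{>0}$, and \emph{non-resonant} otherwise. Points of the two coordinate axes are non-resonant.

\begin{lem}
\label{lem:contents}
If $\tau$ is non-resonant, then a partition is determined by the multiset of the $\tau$-contents of its boxes.
\end{lem}

\begin{proof}
If $\tau_1$ and $\tau_2$ are linearly independent over $\Q$, each box is determined by its content. Otherwise, after rescaling, we may assume that $\tau_1$ and $\tau_2$ are real, with $\tau_1\geq0\geq\tau_2$.

Let $\lambda\neq\mu$, and let $a$ be the first row where they differ, say with $\lambda_a>\mu_a$. The box $(a,\lambda_a)$ belongs to $\lambda\setminus\mu$. Every box $(a',b')$ of $\mu\setminus\lambda$ satisfies $a'>a$ and $b'\leq\mu_a<\lambda_a$. Since $\tau\neq0$, its content is strictly smaller than the content of $(a,\lambda_a)$. So the multisets of contents of $\lambda\setminus\mu$ and $\mu\setminus\lambda$ differ, and hence so do those of $\lambda$ and $\mu$.
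\end{proof}

Let $R_\tau$ be the local ring of $\C^2$ at $\tau$, and let $H_\tau=H\otimes_RR_\tau$.

\begin{lem}
\label{lem:regular}
If $\tau$ is non-resonant, then the $\epsilon_\lambda$ form an $R_\tau$-basis of $H_\tau$, and $e_\lambda\in H_\tau[[z]]$ for every partition $\lambda$ of $n$.
\end{lem}

\begin{proof}
Consider the morphism of algebras $(\phi_\lambda)_\lambda\colon H_\tau\to\prod_\lambda R_\tau$. By Lemma~\ref{lem:contents}, the Chern classes of $\mathcal{O}^{[n]}$, evaluated at $\tau$, separate the partitions of $n$. The morphism is thus surjective modulo the maximal ideal of $R_\tau$, and it is surjective by Nakayama's lemma. Both sides are free of the same rank, so it is an isomorphism. This proves the first claim.

The quantum product makes $H_\tau[[z]]$ a commutative algebra, complete for the $z$-adic topology. The $\epsilon_\lambda$ therefore lift to idempotents of $H_\tau[[z]]$. By uniqueness of the lifting over $K$, these are the $e_\lambda$.
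\end{proof}

\begin{prop}
\label{prop:Theta}
For every partition $\lambda$ of $n$, we can write
\begin{equation}
\label{eq:Theta}
 E_\lambda(t_1,t_2;z)=-c_\lambda-(t_1+t_2)\bigl(\Theta_\lambda(t_2/t_1)-ng_1\bigr),
 \qquad\Theta_\lambda(u)=\sum_{d\geq1}\theta_{\lambda,d}(u)\,z^d,
\end{equation}
where each $\theta_{\lambda,d}$ is a rational function on $\PP^1$ whose poles all lie in $\Q_{>0}$.
\end{prop}

\begin{proof}
We apply $\phi_\lambda$ to the equation $\mathsf{M}e_\lambda=E_\lambda e_\lambda$. Since $\phi_\lambda\circ\mathsf{M}_0=-c_\lambda\phi_\lambda$ and $\phi_\lambda(e_\lambda)\equiv1\bmod z$, we obtain \eqref{eq:Theta} with
\begin{equation}
\label{eq:quotient}
 \Theta_\lambda=\frac{\phi_\lambda(\mathsf{R}e_\lambda)}{\phi_\lambda(e_\lambda)}.
\end{equation}
This series has no constant term. By Lemma~\ref{lem:regular}, its coefficients are regular at every non-resonant $\tau$.

The Hilbert scheme of the plane has trivial canonical bundle, so the quantum product is graded, with $z$ in degree $0$. The idempotents are homogeneous of degree $0$, and the coefficients of $E_\lambda$ are homogeneous of degree $1$ in $t_1,t_2$. Hence the coefficients of $\Theta_\lambda$ are homogeneous of degree $0$. They are therefore rational functions of $u=t_2/t_1$, regular at every $u\in\PP^1\setminus\Q_{>0}$.
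\end{proof}

\subsection{Three specializations}
\label{sec:three}

By Proposition~\ref{prop:Theta}, the series $\Theta_\lambda$ can be evaluated at $u=0$, $u=\infty$ and $u=-1$. Let $r_k(\lambda)$ be the number of rows of $\lambda$ of length $k$, and let $h_k(\lambda)$ be the number of boxes of $\lambda$ with hook length $k$.

\begin{prop}
\label{prop:three}
For every partition $\lambda$, we have
\[
 \Theta_\lambda(0)=\sum_{k\geq1}k^2r_k(\lambda)\,g_k,\qquad
 \Theta_\lambda(\infty)=\sum_{k\geq1}k^2r_k(\lambda')\,g_k,\qquad
 \Theta_\lambda(-1)=\sum_{k\geq1}k\,h_k(\lambda)\,g_k.
\]
\end{prop}

\begin{proof}
Set $t_1=1$ and $t_2=u$. The idempotent $\epsilon_\lambda$ is proportional to the class of the fixed point $I_\lambda$, hence to $P_\lambda^{(-1/u)}$. Both $\epsilon_\lambda$ and $P_\lambda^{(-1/u)}$ are regular and non-zero at $u=0$ and at $u=-1$; for the first one, this is Lemma~\ref{lem:regular}. So $\epsilon_\lambda$ specializes to a non-zero multiple of $m_\lambda$ at $u=0$, and to a non-zero multiple of $s_\lambda$ at $u=-1$.

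We begin with $u=0$. Write $\nu\preceq\kappa$ if the partition $\kappa$ is obtained from $\nu$ by merging some parts. The term of $\mathsf{M}_0$ containing $t_1t_2$ now vanishes. So $\mathsf{M}p_\nu$ is the sum of $\delta_\nu p_\nu$ and of a combination of the $p_\kappa$ with $\nu\prec\kappa$, where
\[
 \delta_\nu=-\sum_a\binom{\nu_a}{2}-\sum_kk^2r_k(\nu)\,g_k+ng_1.
\]
The series $g_k$ are linearly independent and have no constant term, so the $\delta_\nu$ are pairwise distinct.

Expand the eigenvector $e_\lambda|_{u=0}$ in the basis $(p_\kappa)$. The coefficient of $p_\lambda$ is non-zero, because the coefficient of $p_\lambda$ in $m_\lambda$ is non-zero. Choose $\nu\preceq\lambda$ which is minimal for $\preceq$ among the partitions occurring in this expansion. Comparing the coefficients of $p_\nu$ in $\mathsf{M}e_\lambda=E_\lambda e_\lambda$ gives $E_\lambda(1,0;z)=\delta_\nu$. The constant terms give
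\[
 \sum_a\binom{\lambda_a}{2}=\sum_a\binom{\nu_a}{2}.
\]
Merging two parts strictly increases this sum, so $\nu=\lambda$. The first formula now follows from \eqref{eq:Theta}.

Exchanging the two coordinates of $\C^2$ exchanges $t_1$ with $t_2$ and $I_\lambda$ with $I_{\lambda'}$, and it preserves $D$. Hence $\Theta_\lambda(u)=\Theta_{\lambda'}(1/u)$, which gives the second formula.

Finally, take $u=-1$. By Theorem~\ref{thm:OP}(3), the idempotent $e_\lambda$ specializes to $\epsilon_\lambda$. The forms $\phi_\mu$ are the basis dual to the $\epsilon_\mu$. So \eqref{eq:quotient} shows that $\Theta_\lambda(-1)$ is the coefficient of $s_\lambda$ in $\mathsf{R}s_\lambda$. For the Hall scalar product, the Schur functions are orthonormal and $\alpha_k$ is the adjoint of $\alpha_{-k}$. Therefore
\[
 \Theta_\lambda(-1)=\sum_kk\,g_k\,\langle\alpha_ks_\lambda,\alpha_ks_\lambda\rangle.
\]
By the Murnaghan--Nakayama rule, $\alpha_ks_\lambda$ is a signed sum of distinct Schur functions, one for each removable rim hook of length $k$ in $\lambda$. There are $h_k(\lambda)$ such rim hooks, which proves the last formula.
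\end{proof}

\begin{ex}
\label{ex:two}
For $n=2$, a direct computation gives
\[
 \theta_{(2),1}(u)=\frac{2u}{u-1}\qquad\text{and}\qquad\theta_{(1,1),1}(u)=\frac{2}{1-u}.
\]
The values of the first function at $0$, $\infty$ and $-1$ are $0$, $2$ and $1$. As expected, they are the numbers of rows, columns and hooks of length $1$ in the partition $(2)$.
\end{ex}

\section{Symbols and hook lengths}
\label{sec:symbols}

We now show that the difference of two series $\Theta_\lambda$ and $\Theta_\mu$ cannot take the same value at the three points above.

The \emph{symbol} of a partition $\lambda$, for the charge $0$, is the strictly decreasing sequence $\beta_a(\lambda)=\lambda_a-a+1$, for $a\geq1$. The integers missing from it form the strictly increasing sequence $\eta_b(\lambda)=b-\lambda'_b$, for $b\geq1$. A pair $(a,b)$ is a box of $\lambda$ if and only if $\beta_a(\lambda)>\eta_b(\lambda)$, and its hook length is then $\beta_a(\lambda)-\eta_b(\lambda)$.

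\begin{prop}
\label{prop:symbols}
Let $\lambda$ and $\mu$ be partitions of the same integer. Suppose that, for all $k\geq1$,
\begin{equation}
\label{eq:relations}
 k\bigl(r_k(\lambda)-r_k(\mu)\bigr)=k\bigl(r_k(\lambda')-r_k(\mu')\bigr)=h_k(\lambda)-h_k(\mu).
\end{equation}
Then $\lambda=\mu$.
\end{prop}

\begin{proof}
Assume that $\lambda\neq\mu$, and let $k$ be maximal such that $r_k(\lambda)\neq r_k(\mu)$. Exchanging the two partitions if necessary, we may assume that $r_k(\lambda)>r_k(\mu)$. The first row $a_0$ where $\lambda$ and $\mu$ differ then satisfies $\lambda_{a_0}=k>\mu_{a_0}$. By the first equality in \eqref{eq:relations}, the same applies to the conjugates: the first column $b_0$ where they differ satisfies $\lambda'_{b_0}=k>\mu'_{b_0}$. In particular, $\lambda_1\geq\mu_1$ and $\lambda'_1\geq\mu'_1$, that is,
\[
 \beta_1(\lambda)\geq\beta_1(\mu)\qquad\text{and}\qquad\eta_1(\lambda)\leq\eta_1(\mu).
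\]
Let $j$ be the larger of the hook lengths of the boxes $(a_0,1)$ and $(1,b_0)$ of $\lambda$:
\[
 j=\max\bigl(\beta_{a_0}(\lambda)-\eta_1(\lambda),\ \beta_1(\lambda)-\eta_{b_0}(\lambda)\bigr).
\]

We claim that $h_j(\lambda)>h_j(\mu)$. Let $(a,b)$ be a box of $\mu$. If $a\geq a_0$, then
\[
 \beta_a(\mu)-\eta_b(\mu)\leq\beta_{a_0}(\mu)-\eta_1(\mu)<\beta_{a_0}(\lambda)-\eta_1(\lambda)\leq j.
\]
If $b\geq b_0$, then
\[
 \beta_a(\mu)-\eta_b(\mu)\leq\beta_1(\mu)-\eta_{b_0}(\mu)<\beta_1(\lambda)-\eta_{b_0}(\lambda)\leq j.
\]
Thus every box of $\mu$ with hook length $j$ satisfies $a<a_0$ and $b<b_0$. For such a box, $\beta_a(\mu)=\beta_a(\lambda)$ and $\eta_b(\mu)=\eta_b(\lambda)$, so it is also a box of $\lambda$ with hook length $j$. One of the boxes $(a_0,1)$ and $(1,b_0)$ is a further box of $\lambda$ with hook length $j$. This proves the claim.

By \eqref{eq:relations}, we deduce that $r_j(\lambda)>r_j(\mu)$, and so $j\leq k$ by maximality of $k$. On the other hand,
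\[
 j\geq\beta_{a_0}(\lambda)-\eta_1(\lambda)=k+\lambda'_1-a_0.
\]
Hence $\mu'_1\leq\lambda'_1\leq a_0$, and both partitions have at most $a_0$ rows. Their first $a_0-1$ rows agree and $\lambda_{a_0}>\mu_{a_0}$. This gives $|\lambda|>|\mu|$, a contradiction.
\end{proof}

\begin{rem}
The assumption on the sizes is needed: the partitions $(2,2)$ and $(2,1)$ satisfy \eqref{eq:relations}.
\end{rem}

In view of \eqref{eq:Theta}, the next statement is Theorem~\ref{thm:intro-pole}.

\begin{thm}
\label{thm:pole}
Let $\lambda$ and $\mu$ be distinct partitions of $n$. There exists $1\leq d\leq n$ such that $\theta_{\lambda,d}-\theta_{\mu,d}$ has a pole at a point of $\Q_{>0}$.
\end{thm}

\begin{proof}
Suppose not. By Proposition~\ref{prop:Theta}, the functions $\theta_{\lambda,d}-\theta_{\mu,d}$ for $d\leq n$ have no pole on $\PP^1$, so they are constant. The values of $\Theta_\lambda-\Theta_\mu$ at $0$, $\infty$ and $-1$ then agree modulo $z^{n+1}$.

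Since $g_k=z^k+O(z^{k+1})$, the series $g_1,\ldots,g_n$ are linearly independent modulo $z^{n+1}$. Proposition~\ref{prop:three} therefore gives \eqref{eq:relations} for $k\leq n$. For $k>n$, all the terms of \eqref{eq:relations} vanish. By Proposition~\ref{prop:symbols}, we get $\lambda=\mu$, a contradiction.
\end{proof}

\begin{ex}
Take $\lambda=(6,3,2,2,2)$ and $\mu=\lambda'=(5,5,2,1,1,1)$. We have $c_\lambda=c_\mu=21(t_1+t_2)$, and the two partitions have the same hook lengths. So neither the classical eigenvalue nor its first-order quantum correction along $t_1+t_2=0$ tells them apart. However, $\theta_{\lambda,1}-\theta_{\mu,1}$ takes the values $-3$, $3$ and $0$ at $0$, $\infty$ and $-1$, so it has a pole.
\end{ex}

\section{The generation conjecture}
\label{sec:generation}

\subsection{Separation of the eigenvalues}

We return to the surface $S$ of Section~\ref{sec:set-up} and to $X=S^{[n]}$.

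\begin{thm}
\label{thm:main}
Let $\bla$ and $\bmu$ be distinct $l$-partitions of $n$.
\begin{enumerate}
\item If $|\lambda^{(i)}|\neq|\mu^{(i)}|$ for some $i$, then there is an equivariant line bundle $L$ on $S$ such that $E_\bla(D_L)$ and $E_\bmu(D_L)$ have different constant terms.
\item If $|\lambda^{(i)}|=|\mu^{(i)}|$ for all $i$, then $\spe E_\bla(D)\not\equiv\spe E_\bmu(D)\bmod z^{n+1}$.
\end{enumerate}
In particular, the divisors have simple joint spectrum, both for the quantum product and for the punctual product.
\end{thm}

\begin{proof}
(1) Take $i$ minimal such that $|\lambda^{(i)}|\neq|\mu^{(i)}|$, and let $L$ be the line bundle of the toric divisor attached to $\rho_{i-1}$. The only fixed points on this divisor are $o_i$ and, if $i>1$, the point $o_{i-1}$. We have $c_1(L)|_{o_i}=t_1^{(i)}$. By \eqref{eq:DL} and the minimality of $i$,
\[
 \phi_\bla(D_L)-\phi_\bmu(D_L)=\bigl(|\lambda^{(i)}|-|\mu^{(i)}|\bigr)\,t_1^{(i)}\neq0.
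\]

(2) By Propositions~\ref{prop:factorization} and~\ref{prop:Theta}, the coefficient of $z^d$ in $\spe E_\bmu(D)-\spe E_\bla(D)$, for $d\geq1$, is the rational function $\sum_{j=1}^lf_{j,d}$ on $\mathfrak{t}$, where
\[
 f_{j,d}=\bigl(t_1^{(j)}+t_2^{(j)}\bigr)\,\bigl(\theta_{\lambda^{(j)},d}-\theta_{\mu^{(j)},d}\bigr)\bigl(t_2^{(j)}/t_1^{(j)}\bigr).
\]
Choose $i$ such that $\lambda^{(i)}\neq\mu^{(i)}$. By Theorem~\ref{thm:pole}, there exist $1\leq d\leq n$ and $u_0\in\Q_{>0}$ such that $\theta_{\lambda^{(i)},d}-\theta_{\mu^{(i)},d}$ has a pole at $u_0$. Consider the point
\[
 \xi=\rho_{i-1}+u_0\rho_i,
\]
which lies in the interior of $\sigma_i$. We have $t_1^{(i)}(\xi)=1$ and $t_2^{(i)}(\xi)=u_0$. Since $1+u_0\neq0$, the function $f_{i,d}$ is not regular at $\xi$.

Now let $j\neq i$. The point $\xi$ is not in the interior of $\sigma_j$, because distinct cones of a fan have disjoint interiors. The point $-\xi$ is not in the interior of $\sigma_j$ either, because the interiors of $\sigma_i$ and $\sigma_j$ lie in the same open half-plane. Thus the real numbers $t_1^{(j)}(\xi)$ and $t_2^{(j)}(\xi)$ are neither both positive nor both negative, and they are not both zero. They form a non-resonant pair, so $f_{j,d}$ is regular at $\xi$ by Proposition~\ref{prop:Theta}.

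It follows that $\sum_jf_{j,d}$ is not regular at $\xi$. In particular, it is not zero.
\end{proof}

\begin{ex}
For $\mathcal{A}_{l-1}$, in the coordinates of Example~\ref{ex:A}, the poles contributed by the component $\lambda^{(i)}$ lie in the interval $i-1<\xi_1/\xi_2<i$. By Example~\ref{ex:two}, a component $\lambda^{(i)}$ of size $2$ contributes a pole at $\xi_1/\xi_2=i-\frac12$ to the coefficient of $z$. The sign of its residue tells whether the component is $(2)$ or $(1,1)$.
\end{ex}

Let $\mathbb{L}$ be the field of fractions of $\Lambda$, and let $N$ be the number of $l$-partitions of $n$.

\begin{cor}
\label{cor:generation}
The algebra $\QH(X)\otimes_\Lambda\mathbb{L}$ has the following properties.
\begin{enumerate}
\item There is a divisor class $\gamma$ whose quantum powers $1,\gamma,\ldots,\gamma^{*(N-1)}$ form a basis.
\item Every linear endomorphism that commutes with quantum multiplication by the divisors is itself an operator of quantum multiplication.
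\item The product $*$ is the only commutative associative $\mathbb{L}$-bilinear product with unit $1$ for which the divisors act by the given operators.
\end{enumerate}
\end{cor}

\begin{proof}
For $\bla\neq\bmu$, the additive map $\gamma\mapsto E_\bla(\gamma)-E_\bmu(\gamma)$ is non-zero on the lattice spanned by $D$ and the $D_L$, and it takes values in a torsion-free group. We can thus choose $\gamma$ outside the kernels of these finitely many maps. Its eigenvalues are pairwise distinct, and (1) follows from the Vandermonde determinant.

An endomorphism commuting with $\gamma*$ is diagonal in the basis $(e_\bla)$, which gives (2). For another product as in (3), multiplication by a class $\omega$ commutes with the divisors. By (2), it is equal to $\omega'*$ for some $\omega'$, and evaluation at $1$ shows that $\omega'=\omega$.
\end{proof}

\subsection{The case of $\mathcal{A}_{l-1}$}

The surface $\mathcal{A}_{l-1}$ satisfies our hypothesis. Maulik and Oblomkov work with the divisor $D$ and with $l-1$ divisors $(1,\omega_i)$, induced by a basis of $H^2(\mathcal{A}_{l-1})$. Up to scalars in $R$, the latter span the same space as the classes $D_L$. Theorem~\ref{thm:main} therefore proves Conjecture~\ref{conj:generation}, and the proof of Theorem~\ref{thm:intro-main} is complete. The results of \cite{MOb,MOb-DT,Maulik,CG} that assume the generation conjecture now hold without this assumption.

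We spell out one of them. Let $q,s_1,\ldots,s_{l-1}$ be the quantum parameters recording the degrees of a curve with respect to $D$ and the $(1,\omega_i)$, and let $\mathbb{F}=K(q,s_1,\ldots,s_{l-1})$. The main theorem of \cite{MOb} gives explicit matrices, with entries in $\mathbb{F}$, for quantum multiplication by these divisors.

\begin{cor}
All the structure constants of the small quantum cohomology of $\mathcal{A}_{l-1}^{[n]}$ belong to $\mathbb{F}$. They are computed from the operators of \cite{MOb} by linear algebra.
\end{cor}

\begin{proof}
Let $\gamma$ be as in Corollary~\ref{cor:generation}(1). Its quantum powers have coordinates in $\mathbb{F}$. Solving a linear system over $\mathbb{F}$, we can write any $\omega\in H_T^*(X)$ as $P(\gamma*)(1)$, with $P\in\mathbb{F}[x]$ of degree less than $N$. Then $\omega*=P(\gamma*)$.
\end{proof}

\section{Questions}
\label{sec:questions}

\subsection{Compact surfaces}

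The half-plane hypothesis cannot simply be dropped from Theorem~\ref{thm:main}. On $\PP^1\times\PP^1$, the four fixed points form two pairs of opposite points, which give two fixed points of the Hilbert scheme of $2$ points. Every class $D_L$ has the same restriction to both of them. Since $E_{(1)}=0$, they also have the same punctual eigenvalues. For a complete fan, the poles contributed by a cone can meet those contributed by cones on the opposite side, and our argument does not apply.

\begin{qu}
For which projective toric surfaces do the divisors have simple joint spectrum for the full equivariant quantum product of the Hilbert schemes?
\end{qu}

\subsection{Other quiver varieties}

The Hilbert schemes of $\mathcal{A}_{l-1}$ are Nakajima varieties of the cyclic quiver with a one-dimensional framing, and Theorem~\ref{thm:main} answers the question of Maulik and Okounkov for them. With a framing of higher rank, the eigenvalues have further poles, which involve the framing parameters and are not separated by the fan. For the Kleinian singularities of types $D$ and $E$, only a one-dimensional torus acts, so there is no ratio $t_2/t_1$ to vary.

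\begin{qu}
Do the divisors have simple joint spectrum for the moduli spaces of framed sheaves of higher rank on $\mathcal{A}_{l-1}$, and for the Hilbert schemes of the minimal resolutions of types $D$ and $E$?
\end{qu}

\end{document}
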